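# Rotation Distance Is Hard to Approximate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the flip distance between two triangulations of a convex polygon, equivalently the rotation distance between two binary trees, is NP-hard to approximate within some constant factor greater than 1. Previously only exact computation was known to be NP-hard, and the existence of an approximation scheme was open even for simple polygons. The proof includes a PCP theorem for constraint graphs with a book embedding in a bounded number of pages.

## 1. Introduction

A *flip* replaces a diagonal of a triangulation by the other diagonal of the convex quadrilateral formed by its two triangles. The *flip distance* $d(T,T')$ is the least number of flips that turn $T$ into $T'$. For a convex polygon it equals the rotation distance between the dual binary trees, and the graph distance on the associahedron [STT].

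**Previous results.** The complexity question goes back to Culik and Wood [CW].

- For planar point sets, flip distance is NP-hard (Lubiw and Pathak [LP], Pilz [Pi]) and APX-hard [Pi].
- Aichholzer, Mulzer and Pilz [AMP] proved NP-hardness for simple polygons. They asked whether there is a polynomial-time approximation scheme (PTAS).
- In 2026, Dorfer [D] proved NP-hardness for convex polygons.
- The best known approximation ratio for convex polygons is 2 (see [CS, D]).

The reductions in [AMP] and [D] start from planar problems and do not exclude a PTAS. We exclude one, already for convex polygons.

**Theorem 1.** *There is $\varepsilon>0$ such that, given triangulations $T,T'$ of a convex $n$-gon and an integer $k$, it is NP-hard to distinguish $d(T,T')\le k$ from $d(T,T')\ge k+\varepsilon n$.*

Since $d(T,T')\le 2n$, rotation distance has no polynomial-time $(1+\varepsilon/3)$-approximation unless P = NP. This answers the question of [AMP] and strengthens [D]. All our reductions are deterministic. The constant $\varepsilon$ is very small, and we do not estimate it.

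The union $T\cup T'$ is a planar graph, and optimization problems on planar graphs often have approximation schemes. We obtain the necessary nonplanar structure from the middle of a short flip sequence. There, distant parts of the polygon can save flips by becoming temporarily connected. These connections are limited to boundedly many noncrossing layers, so we need a PCP with the same structure.

**Theorem 2.** *There are constants $s,\kappa$ and $\varepsilon_0>0$ for which the following is NP-hard. The input consists of $\nu$ linearly ordered variables over $\{0,1\}^s$ and binary constraints partitioned into $\kappa$ pages, each page being a noncrossing matching. Distinguish satisfiable instances from those in which every assignment violates at least $\varepsilon_0\nu$ constraints.*

Section 2 states an intermediate matching problem, and Sections 3–6 reduce it to flip distance. Section 7 derives its hardness from Theorem 2, which is proved in Section 8.

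## 2. Preliminaries

Two chords *cross* if they have four distinct, alternating endpoints. We use four standard facts.

**(A)** Triangulations of a convex polygon that differ in $k$ diagonals are at distance at most $2k$. To see this, flip both to a fan in each region cut out by the common diagonals.

**(B)** Contracting a boundary edge $e$ maps triangulations to triangulations. A flip that changes the triangle on $e$ becomes trivial, and every other flip remains a flip [Po].

**(C)** If noncrossing chords have their endpoints in $r$ disjoint intervals, they join at most $2r$ pairs of distinct intervals. This follows from outerplanarity.

**(D)** A bipartite graph with a fractional matching of value $v$ has a matching of size at least $v$.

A *layered instance* is a sequence of $N$ *items*. Each item is a *demand* or a *supply* and has a *level* in $\{0,\dots,K-1\}$. A *link* joins a demand and a supply of the same level. A matching of links is *$r$-separated* if no two of its links whose levels differ by at most $r$ cross.

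**Theorem 3.** *For some constants $K$ and $\varepsilon_1>0$, it is NP-hard to distinguish the following layered instances.*

- *YES: some 2-separated matching covers all demands.*
- *NO: every 1-separated matching misses at least $\varepsilon_1N$ demands.*

## 3. Strips

A *strand* is a path of consecutive boundary vertices of a convex polygon. A *triangulation of a strand* is a triangulation of its convex hull, with the boundary edges included among its edges.

A *strip* is a convex polygon whose vertices are partitioned into an upper and a lower strand, both ordered from left to right. In a triangulated strip, a *rung* is an edge between the two strands. The rungs are ordered from left to right. Two consecutive rungs bound a triangle whose third side, its *base*, has both ends on one strand.

Writing $a$ for an upper base and $b$ for a lower base gives the *word* of the triangulation, as for double chains in [HNU, AMP]. Each word determines a unique triangulated strip in which all diagonals are rungs.

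There are three kinds of flips, according to how the four vertices are distributed between the strands.

- With a $4+0$ distribution, the word is unchanged.
- With $3+1$, the flip is a *merge*, $aa\to a$ or $bb\to b$, or the inverse of a merge.
- With $2+2$, the flip is a *swap* $ab\leftrightarrow ba$.

A *corner* is a rung between two different letters. Consecutive corners share a vertex. The corners therefore form a path alternating between the strands, which we call the *zigzag*. An interior vertex of a strand lies on the zigzag exactly when it is the apex of a triangle of the word. Define
$$\Phi=(\text{length of the word})+\tfrac12(\text{number of corners}).$$

A *cancellation* is a swap of the form $abab\to aabb$ or $baba\to bbaa$. Merges and cancellations are *good* flips, and all others are *bad*. A good flip lowers $\Phi$ by 1. A bad flip changes $\Phi$ by an amount in $[-\frac12,1]$.

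Geometrically, a cancellation takes four consecutive zigzag vertices $(p,z,z',s)$ and flips $zz'$ to $ps$. It removes $z$ and $z'$ from the zigzag. The edges $pz'$ and $zs$ are bases at that moment. In particular,

$$\text{when a vertex is cancelled, its two zigzag neighbours are joined by an edge.}\tag{1}$$

A *separation* of a triangulated strip $S$ is a flip sequence from $S$ to a triangulation that contains a triangulation of each strand. Its final word is $ab$ or $ba$, with $\Phi=5/2$. So a separation with $\ell$ flips, of which $\beta$ are bad, satisfies
$$\Phi(S)-\tfrac52+\tfrac12\beta\ \le\ \ell\ \le\ \Phi(S)-\tfrac52+2\beta.\tag{2}$$

## 4. The gadgets and completeness

Fix a layered instance and an integer $W\ge2$. Until $W$ is chosen, implied constants may depend on $K$ and $\varepsilon_1$, but not on $W$.

Let $m=3K+4$. We build strands $X_0,\dots,X_m$ and triangulated strips $S_0,\dots,S_{m-1}$, where $S_s$ has upper strand $X_s$ and lower strand $X_{s+1}$. Level $j$ uses six strands:

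- the *inner* strands $X_{3j+3},X_{3j+4}$;
- the *outer* strands $X_{3j+2},X_{3j+5}$;
- the *fringe* strands $X_{3j+1},X_{3j+6}$.

Adjacent levels share an outer strand.

An item of level $j$ receives the words below. The symbols $x,o,f$ stand for the letter of the inner, outer or fringe strand of the strip concerned.

| Strips | Name | Demand | Supply |
|---|---|---|---|
| $3j+3$ | core | $(aabb)^W$ | $(ab)^W$ |
| $3j+2,\ 3j+4$ | side | $(xox)^W$ | $(xo)^W$ |
| $3j+1,\ 3j+5$ | buffer | $(of)^W$ | $(of)^W$ |
| $3j,\ 3j+6$ | end | $f^W$ | $f^W$ |

In all other strips its word is empty. If $w_1,\dots,w_N$ are the items' words in strip $s$, then $S_s$ is the triangulation by rungs with word
$$ab\;w_1\;ab\;w_2\cdots ab\;w_N\;ab.$$

The two strips at a strand give each item the same number of edges on it, so the strands are well defined. These edges form the item's *zone* on that strand. Zones are vertex-disjoint and appear in the order of the items. The strands have $n_0=O(NW)$ vertices in total, and $X_0$ and $X_m$ have $N+1$ edges each.

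For triangulations $M_0,\dots,M_m$ of the strands, consider the sum over $s$ of the length of a shortest separation of $S_s$ ending with $M_s$ and $M_{s+1}$. Let $D^*$ be the minimum of this sum over all choices of the $M_i$. Put
$$\Phi^*=\sum_s\bigl(\Phi(S_s)-\tfrac52\bigr).$$

**Proposition 4.** *For a YES instance, $D^*\le\Phi^*+O(N)$.*

*Proof.* Fix a 2-separated matching covering all demands. We separate every strip using only merges and swaps. The basic move is
$$abab\to aabb\to ab,\tag{$*$}$$
or the same with the letters exchanged. It consists of three good flips.

First treat each unmatched supply. Reduce its word to at most two letters by repeatedly applying $(*)$ at its left end, or by merging there in an end strip. In both strips at a zone, this creates the fan from the zone's left endpoint.

The items with nonempty words in a given strip have levels differing by at most 2. Their links therefore do not cross, and we process them innermost first.

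Consider a link between $P$ and $Q$, with $P$ on the left. The current word contains $UZV$, where $U$ and $V$ are the words of $P$ and $Q$. The word $Z$ consists of padding and remnants of processed items, and contains both letters. Any three consecutive letters can be shortened by at most one swap and one merge. So $O(|Z|)$ flips reduce $Z$ to either $ab$ or $ba$, as we choose. We call the result the *centre* and write it in brackets.

On any one strand, number the vertices of $P$'s zone $p_0,p_1,\dots$ from the right, and those of $Q$'s zone $q_0,q_1,\dots$ from the left. The centre initially has base $p_0q_0$. A *ladder* is a sequence of edges $p_iq_k$ that starts at $p_0q_0$, increases one index by one at each step, and exhausts both zones.

We describe the routines from the core outwards.

*Core strip.* Start with centre $[ab]$. Its left neighbour is $b$ and its right neighbour is $a$, so swapping its letters is a cancellation. Then merge the adjacent run of equal letters on each side into the centre, one letter at a time. We are now in the same situation with $a$ and $b$ exchanged. Both $U$ and $V$ have $2W$ runs, so repetition absorbs them using only good flips. This creates a ladder on each inner strand.

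*Side strips.* Suppose $P$ is the demand, and use centre $[xo]$. We can extend its $x$-base one edge to the left by $x[xo]\to[xo]$ or $xo[xo]\to[xo]$. One of these applies to every nonempty prefix of $(xox)^W$. We can extend it one edge to the right by $[xo]xo\to[xo]$. Hence we can produce any ladder on the inner strand, and we produce the one from the core strip. This creates some ladder on the outer strand.

If $Q$ is the demand, use the mirror image, with centre $[ox]$. First merge the last letter of $U$ into the centre. Only the first letter of $U$ may need a bad swap before it is merged.

*Buffer strips.* Reduce $Z$ to $of$ and include the last letter of $U$ in the centre, giving $[fof]$. The moves $fo[fof]\to[fof]$ and $[fof]of\to[fof]$ are instances of $(*)$. They extend the $o$-base one edge to the left or right. Again, only the first letter of $U$ may need a bad swap. So we can reproduce the ladder on the outer strand. On the fringe strand this creates the fan from $p_0$ to both zones.

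*End strips.* Put the centre's letter $f$ on the right. Merge $U$ into one letter, starting from its right end, and merge $V$ into the centre letter by letter. This creates the same fan from $p_0$.

Each routine leaves at most three letters. After processing all links, reduce the remaining word to two letters. Altogether there are $O(N)$ flips outside the routines and $O(N)$ bad flips. By (2), the total length is $\Phi^*+O(N)$.

On each strand, the routines of the two adjacent strips create the same edges, and these edges are never removed. The two resulting triangulations of the strand thus differ in $O(N)$ diagonals. By (A), $O(N)$ more flips make them equal. ∎

## 5. Soundness

**Proposition 5.** *There is $c>0$, independent of $W$, such that $D^*\ge\Phi^*+(cW-1)N$ for every NO instance.*

Fix $M_0,\dots,M_m$ and separations attaining $D^*$. Let $\beta$ be the total number of bad flips, and put $\delta=\beta+N$. We will find a 1-separated matching that misses $O(\delta/W)$ demands. For a NO instance this forces $\delta=\Omega(NW)$, and (2) then gives the proposition.

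### 5.1 Clean vertices

A vertex is *dirty* if it is an endpoint of a zone or strand, or one of the four vertices of a bad flip in any strip. Otherwise it is *clean*. There are $O(\delta)$ dirty vertices.

A *token* of a strip is a vertex of its initial zigzag. Each separation has the following properties.

**(F1)** *Once present, an edge within $X_i$ that has a clean endpoint belongs to $M_i$.* Indeed, good flips remove only rungs.

**(F2)** *No clean vertex ever joins the zigzag, and every clean token leaves it in a cancellation.* Merges do not change the corners, and a bad flip changes only corners with two dirty endpoints. The final zigzag consists of two strand endpoints.

**(F3)** *If a set of clean vertices forms a subpath of the zigzag at some time, then at every later time its surviving vertices form a subpath, in the same order.* Only cancellations affect corners at these vertices, and a cancellation replaces $p,z,z',s$ by $p,s$.

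In a cancellation $(p,z,z',s)$, call $s$ the *parent* of $z$, and $p$ the parent of $z'$. We may read the quadruple in either direction. By (1) and (F1), a clean token on $X_i$ is joined to its parent in $M_i$. The parent is either dirty or a clean token that is cancelled later. This gives:

**(F4)** *Following parents from a clean token on $X_i$ gives a path in $M_i$ that runs through clean tokens of the same strip and ends at a dirty vertex.*

### 5.2 Pieces

An item's core word and two side words each consist of $W$ repetitions of a short word. Its $k$-th *period* is the set of vertices of the triangles in the $k$-th repetition of these three words. A *piece* is the union of a maximal run of consecutive periods that contain only clean vertices.

There are $O(\delta)$ pieces, and they are disjoint. All but $O(\delta)$ tokens of core strips lie in pieces. A piece meets each of its four strands in an interval.

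In its core strip and in each of its side strips, a piece corresponds to a factor of the word containing both letters. Its tokens there are the endpoints of the corners within or bounding that factor. They form a subpath of the initial zigzag, so (F3) applies to them.

Let $X$ be an inner strand of some level, and let $M$ be its triangulation. Tokens on $X$ are of two *kinds*, core and side, according to the strip. In a demand zone of that level, the even interior vertices are core tokens only, and the odd ones are side tokens only.

**Lemma 6.** *Consider the edges of $M$ that join two tokens of the same kind lying in demand pieces.*

1. *No such edge has both ends in one piece.*
2. *At most one such edge of each kind joins two given pieces.*

*Proof.* Suppose otherwise. Consider the region cut off by the edge in case 1, or the region between the two edges in case 2. All its vertices lie in the pieces concerned, so they are clean. Because the kinds alternate, the region contains a token of the other kind.

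By (F4), the parent path of this token must leave the region. It can do so only through an endpoint of a bounding edge. These endpoints are clean and are not tokens of its kind, a contradiction. ∎

### 5.3 Cancellations in the core

Call a core cancellation $(p,z,z',s)$ *regular* if both $z$ and $z'$ lie in pieces that, just before it, have at least three surviving core tokens.

Only $O(\delta)$ core cancellations are irregular. A cancelled vertex outside the pieces was either one of $O(\delta)$ tokens, or joined the zigzag at a bad flip, and a bad flip adds at most four vertices. The last two tokens of each piece account for $O(\delta)$ further cancellations.

Consider a regular cancellation with $z$ in piece $I$ and $z'$ in piece $J$.

- If $I=J$, then (F3) gives $p\in I$ or $s\in I$. By Lemma 6, $I$ is not a demand piece.
- If $I\ne J$, then (F3) gives $p\in I$ and $s\in J$. The edges $zs$ and $pz'$ join $I$ to $J$, one on each inner strand, and they persist by (F1).

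By (C), only $O(\delta)$ pairs $I\ne J$ occur. Call such a pair *heavy* if it has at least seven regular cancellations. The other pairs account for $O(\delta)$ cancellations.

**Lemma 7.** *If $I,J$ is heavy, then the final triangulation of each inner strand has four vertex-disjoint edges joining core tokens of $I$ to core tokens of $J$.*

*Proof.* Write the regular cancellations of the pair with $z\in I$. After the first one, the surviving core tokens of $I\cup J$ form a subpath, say with $I$ first. By (F3), each subsequent one removes the last survivor of $I$ and the first survivor of $J$. Hence the vertices $p,s$ of one of these cancellations are gone after the next.

It follows that the vertices $p$ are distinct, as are the vertices $s$. The same clearly holds for $z$ and for $z'$. Four of the cancellations have $z$ on the same strand. Their edges $zs$ and $pz'$ are as required. ∎

By Lemma 6, two demand pieces cannot form a heavy pair. We conclude that

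$$\begin{gathered}\text{all but }O(\delta)\text{ core tokens of demands are removed by regular}\\ \text{cancellations of heavy demand–supply pairs.}\end{gathered}\tag{3}$$

### 5.4 Propagation to the outer strands

**Lemma 8.** *If a demand piece $I$ and a supply piece $J$ form a heavy pair, then the final triangulation of each outer strand has an edge between $I$ and $J$.*

*Proof.* Consider a side strip with inner strand $X$ and outer strand $Y$. The four edges on $X$ from Lemma 7 are nested. Call them $e_1,\dots,e_4$ in order. Choose side tokens $y,y^*\in I\cap X$, with $y$ between $e_1$ and $e_2$, and $y^*$ between $e_3$ and $e_4$.

The parent $t$ of $y$ lies in the closed region between $e_1$ and $e_2$, hence in $I\cup J$. It is therefore a clean side token, and Lemma 6 gives $t\in J$. Likewise the parent $t^*$ of $y^*$ lies in $J$. The two regions are disjoint, so $t\ne t^*$.

By symmetry, assume that $y$ is cancelled before $y^*$, in the cancellation $(p,y,y',t)$. Both $y^*$ and $t^*$ survive it. Just before it, the surviving tokens of $I$ in this strip form a subpath that contains $y$ and $y^*$ but not $t$. Hence $p\in I$.

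Just after it, the surviving tokens of $I\cup J$ form a subpath, with those of $I$ first and those of $J$ beginning at $t$. In particular, $t$ lies between $y^*$ and $t^*$.

When $y^*$ is cancelled, the only zigzag vertex between $y^*$ and $t^*$ lies on $Y$. So $t$ was cancelled earlier, while $y^*$ and $t^*$ still survived. By (F3), the neighbours of $t$ at that moment lay in $I\cap Y$ and $J\cap Y$. By (1) and (F1), they are joined in the final triangulation of $Y$. ∎

*Proof of Proposition 5.* Form a bipartite multigraph on demands and supplies, with one edge for each cancellation in (3). Every item has exactly $2(W-1)$ core tokens interior to its inner zones. Weight $1/(2W-2)$ on each edge therefore gives a fractional matching. By (3) and (D), some matching in this graph misses $O(\delta/W)$ demands.

Two of its links on equal or adjacent levels have a common outer strand. If they crossed, Lemma 8 would give two crossing edges in that strand's triangulation. So the matching is 1-separated. ∎

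## 6. Assembling one convex polygon

We use large fans to force all strips to be separated. Large fans are also the forcing device in [D].

**Proposition 9.** *In polynomial time one can construct an integer $\Lambda=O(n_0)$ and triangulations $T,T'$ of a convex polygon with $O(n_0)$ vertices such that*
$$(m+1)\Lambda+D^*\ \le\ d(T,T')\ \le\ (m+1)\Lambda+D^*+O(N).$$

*Proof.* The boundary consists of the vertex-disjoint paths
$$X_0,X_1,\dots,X_m,Z_m,\dots,Z_1,Z_0$$
in this cyclic order, where each $Z_i$ has $\Lambda$ edges. The strands are traversed alternately from left to right and from right to left, so that $X_s\cup X_{s+1}$ spans strip $s$.

Let $\alpha_i$ and $\omega_i$ be the first and last vertices of $X_i$ in the cyclic order. Put $(a_i,b_i)=(\alpha_i,\omega_i)$ for even $i$, and $(a_i,b_i)=(\omega_i,\alpha_i)$ for odd $i$.

- $T$ contains $S_s$ for every even $s$, and joins $a_i$ to every vertex of $Z_i$.
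- $T'$ contains $S_s$ for every odd $s$, and joins $b_i$ to every vertex of $Z_i$.

If $X_0$ or $X_m$ lies in no strip of $T$, give it an arbitrary triangulation in $T$, and do likewise for $T'$. In each case the specified edges do not cross. Complete both triangulations arbitrarily, which takes $O(m)$ more diagonals.

*Upper bound.* Take optimal $M_0,\dots,M_m$. Separate the even strips, and use $O(N)$ flips to adjust the two extreme strands, so that all $M_i$ are present.

By (A), $O(m)$ further flips create, for each $i$, the triangle on $a_ib_i$ adjacent to the fan over $Z_i$. Then $\Lambda$ flips per fan move its apex from $a_i$ to $b_i$. After $O(N)$ more adjusting flips, run the separations of the odd strips backwards. This proves the upper bound for every $\Lambda$.

By (A), $D^*=O(n_0)$. Hence
$$d(T,T')\le(m+1)(\Lambda-1)+Cn_0$$
for an integer constant $C$ independent of $\Lambda$. Set $\Lambda=10Cn_0$.

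*Lower bound.* Take a shortest flip sequence. For every interior vertex $v$ of every $Z_i$, designate one flip that creates $vb_i$. At most $Cn_0$ flips are not designated. So each $Z_i$ has two consecutive interior vertices $v_i,v_i'$ at which only designated flips create diagonals.

The triangle on the edge $v_iv_i'$ then always has apex $a_i$ or $b_i$. Call it *wall $i$*. It changes exactly once, because the first change destroys $v_ia_i$ or $v_i'a_i$, which is never recreated. At that flip the edge $a_ib_i$ is present. Let $M_i$ be the triangulation of $X_i$ at that moment.

The walls cut the polygon into $m+2$ *chambers*. Apart from the $m+1$ flips that change a wall, every flip lies in one chamber.

Consider the chamber between walls $s$ and $s+1$, for $s$ even. Initially it is a polygon $\Pi$ that contains $S_s$, and its other vertices lie on $Z_s\cup Z_{s+1}$. When wall $i\in\{s,s+1\}$ changes, the chamber loses $M_i$ and one triangle on $a_ib_i$. Keep frozen copies of the lost parts. The flips in this chamber then form a flip sequence of the fixed polygon $\Pi$, ending in a triangulation that contains $M_s$ and $M_{s+1}$.

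In this sequence, the triangle on each edge of $Z_i$ in $\Pi$ starts with apex $a_i$ and ends with apex $b_i$. Contract these edges one at a time. By (B), each contraction eliminates at least one flip, and the remaining edges keep their initial and final apexes. Finally, contract the two remaining vertices outside the strip into $\alpha_s$. What is left is a separation of $S_s$ ending with $M_s$ and $M_{s+1}$.

So the number of flips in the chamber is at least the length of such a separation, plus the number of edges of $Z_s$ and $Z_{s+1}$ in the chamber. For odd $s$, reverse time. In the two extreme chambers, the same contraction argument gives one flip per edge of $Z_0$ or $Z_m$. Summing,
$$d(T,T')\ge(m+1)+(m+1)(\Lambda-1)+D^*.\qquad∎$$

**Proof of Theorem 1 from Theorem 3.** Put $k_0=(m+1)\Lambda+\Phi^*$. By Propositions 4, 5 and 9, YES instances give $d(T,T')\le k_0+C_1N$, and NO instances give $d(T,T')\ge k_0+(cW-1)N$. The constants $C_1$ and $c$ do not depend on $W$.

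Fix a constant $W$ with $cW\ge C_1+2$, and put $k=\lfloor k_0+C_1N\rfloor$. The gap is at least $N$, and the polygon has $O(N)$ vertices. ∎

## 7. Hardness of layered matching

We prove Theorem 3 from Theorem 2. Temporarily, items also have *colours*, and a link must join items of equal colour. In Steps 1 and 2, the YES case only asks for a 1-separated matching.

### Step 1: one colour per demand

Give each variable an interval of the line, in the given order. Inside it, place one block for each of the variable's $s$ bits. A block has six consecutive slots. On every level it contains one demand and two supplies, which share a private colour and are placed as follows.

| Level | Demand | Supply for value 0 | Supply for value 1 |
|---|---|---|---|
| even | slot 3 | slot 1 | slot 5 |
| odd | slot 6 | slot 4 | slot 2 |

The order within a slot is arbitrary. Links of a block on adjacent levels cross exactly when they represent different values.

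The *port for value 1* is the gap between slots 1 and 2. The *port for value 0* is the gap between slots 3 and 4. No link for value $v$ passes over the port for $v$. Every even-level link for the opposite value does.

Write each constraint as a conjunction of at most $2^{2s}$ nonempty clauses on the bits of its two variables. Reserve a separate even level for each pair (page, clause number). This determines the constant number of levels.

For each clause, add a demand of a new colour on its level. Place it in the interval of one of the two variables, outside the blocks. For each literal of the clause, add a supply of that colour and level in the port for the satisfying value. There are $N=O(\nu)$ items.

Given a satisfying assignment, link each block according to its bit, and link each clause to a true literal. Clause links cross no block links. Clause links on one level do not cross each other, because a page is a noncrossing matching. So all demands are covered by a 1-separated matching.

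Conversely, take any 1-separated matching. A block whose demands are all matched represents a single value. Assign that value to its bit, and assign the remaining bits arbitrarily. A matched clause all of whose blocks are fully matched is satisfied. Each unmatched demand affects $O(1)$ constraints. So in the NO case at least $\varepsilon'N$ demands are missed, for a constant $\varepsilon'>0$.

### Step 2: constantly many colours

This step is similar in spirit to synchronization strings [HS]. We map the old colours to a set of $Q$ new colours, which preserves YES instances. Call a link *false* if its items had different old colours.

Let $K'$ be the number of levels, and put $\gamma=\varepsilon'/(2K')$. It suffices to ensure that every noncrossing matching has at most $\gamma N$ false links. Deleting the false links on each level then shows that NO instances retain a gap of $\varepsilon'N/2$.

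Cut the sequence into $\lceil N/b\rceil$ intervals of at most $b=\lceil\log_2N\rceil$ items, and put $g=\lceil\gamma b/6\rceil$. A *witness* is a noncrossing matching of $g$ demand–supply pairs, each with two different old colours, contained in the union of at most two intervals.

A noncrossing matching is determined by marking each item as a left end, a right end or unused. So there are at most $N^23^{2b}\le36^b$ witnesses, and they can be listed in polynomial time.

Choose the colour map uniformly at random. A witness defines a loopless multigraph on the old colours. Its demands have distinct old colours, so this graph has at least $g$ non-isolated vertices, and hence a forest with at least $g/2$ edges. All pairs of the witness therefore become monochromatic with probability at most $Q^{-g/2}$.

For a constant $Q>36^{12/\gamma}$, the expected number of such witnesses is less than 1. The method of conditional expectations finds, in polynomial time, a map with none.

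By (C), a noncrossing matching uses at most $3\lceil N/b\rceil\le6N/b$ pairs of intervals, counting an interval paired with itself. Each pair carries fewer than $\gamma b/6$ false links. The total is at most $\gamma N$, as required.

### Step 3: no colours

Let the current gap be $\varepsilon''N$, and put $B=\lceil4/\varepsilon''\rceil$. For $c=1,\dots,Q$, define the binary word
$$u_c=(0^{\ell_c}1^{\ell_c})^{B^c},\qquad \ell_c=B^{2(Q-c)}.$$
It has $2B^c$ runs and length $2B^{2Q-c}$.

Replace a demand of colour $c$ and level $j$ by a sequence of demands spelling $u_c$, where letter $i$ means level $2j+i$. Replace a supply likewise by supplies spelling the reverse of $u_c$. The size grows by a constant factor.

In the YES case, replace each link by a nested bundle of links. New levels differing by at most 2 come from old levels differing by at most 1. So the result is 2-separated.

Conversely, suppose a 1-separated matching of the new instance misses $u$ demands. All but at most $u$ old demands are fully matched. Let $D$ be one of these, of colour $c$. The links on levels $2j$ and $2j+1$ do not cross. So the letters of $D$ matched into a given old supply $S$ form a contiguous factor of $u_c$. Give $(D,S)$ weight equal to the length of this factor divided by $|u_c|$.

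This weight is at most $1/B$ in each of the following cases.

- The colour of $S$ is greater than $c$. Then $S$ has length at most $|u_c|/B$.
- The colour of $S$ is less than $c$. Then the factor has at most $2B^{c-1}$ runs.
- The factor uses only one letter.

By (C), at most $2N$ pairs have positive weight. Discard those of weight at most $1/B$. The remaining pairs have equal colours, so their weights form a fractional matching. Each has links on both of its new levels. Hence remaining pairs on equal or adjacent old levels do not cross.

By (D), the old instance has a 1-separated matching that misses at most $u+2N/B$ demands. In the NO case this gives $u\ge\varepsilon''N/2$. Theorem 3 follows. ∎

## 8. A PCP in a bounded number of pages

We first adapt the algebraic proof of the PCP theorem [AS, ALMSS] so that all queries are translates of one random point. We then express translations by increasing maps. We use three published results.

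**Low-degree test** [FS]. There is a constant $c_0$ with the following property for primes $p\ge c_0d$. Let $f:\mathbb F_p^k\to\mathbb F_p$. Suppose univariate polynomials $L_{y,g}$ of degree at most $d$ satisfy
$$\Pr_{y,g,\lambda}[L_{y,g}(\lambda)\ne f(y+\lambda g)]\le\eta\le1/10.$$
Then $f$ is $2\eta$-close to a polynomial of total degree at most $d$.

**Linearity test** [BLR, BCHKS]. If $f:\mathbb F_2^k\to\mathbb F_2$ satisfies $f(g)+f(g')=f(g+g')$ with probability at least $1-\eta$, then $f$ is $\eta$-close to a linear function.

**Monotone expanders** (Bourgain and Yehudayoff [BY]). There are constants $\Delta$ and $c_1>0$ such that, for every $n$, one can construct in polynomial time $\Delta$ strictly increasing partial maps $\psi:[n]\to[n]$ with the following property. At least $c_1|A|$ of the pairs $(v,\psi(v))$ leave any set $A$ with $|A|\le n/2$. (The theorem is for large $n$. For bounded $n$, use $v\mapsto v\pm1$.)

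### 8.1 Shift systems

A *shift system* of *width* $w$ consists of:

- a finite abelian group $G$, given as a product of cyclic groups;
- a finite set $R=R_1\times\dots\times R_t$, whose factors are called *rounds*;
- indices $j_1,\dots,j_q\in\{0,\dots,t\}$ and *shifts* $h_1,\dots,h_q:R\to G$;
- a circuit $C_{r,x}$ with at most $w$ gates for each $(r,x)\in R\times G$.

Write $r|j=(r_1,\dots,r_j)$. A *proof* assigns a table $f_\rho:G\to\{0,1\}^w$ to each prefix $\rho$, including the empty one. The test picks $(r,x)$ uniformly and applies $C_{r,x}$ to the $q$ entries
$$f_{r|j_i}(x+h_i(r)).$$
The *size* is $|G||R|$. The numbers $t$ and $q$ will always be bounded by constants.

**Lemma 10.** *Fix $q$, and let $\eta=1/100$. For every large $w$ there are a group $G'$, a map $\mathrm{Enc}$ from $w$-bit strings to tables on $G'$, and a map $\mathrm{Dec}$ from tables to strings, with the following property. For each circuit $C$ with at most $w$ gates on $q$ such strings, there is a shift system $V_C$ over $G'$ that may also query input tables $u_1,\dots,u_q$ at shifted positions, such that:*

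1. *Only the circuits of $V_C$ depend on $C$. Its numbers of rounds and queries depend only on $q$.*
2. *If $C(\sigma_1,\dots,\sigma_q)=1$ and $u_i=\mathrm{Enc}(\sigma_i)$, then some proof is always accepted.*
3. *If some proof is rejected with probability less than $\eta$, then $C(\mathrm{Dec}\,u_1,\dots,\mathrm{Dec}\,u_q)=1$.*

*Either of the following sets of parameters can be achieved:*

- *(a) size and construction time $\mathrm{poly}(w)$, width $\mathrm{polylog}\,w$, and $O(\log w/\log\log w)$ cyclic factors;*
- *(b) size and construction time $2^{\mathrm{poly}(w)}$, width $O(1)$, and $\mathrm{poly}(w)$ cyclic factors.*

*Proof of (a).* Express $C=1$ by a 3-CNF on $O(w)$ variables that include the input bits. Let $H=\{0,\dots,h-1\}$ with $h=\lceil\log_2 w\rceil$. Index the variables by $H^k$, where $k=O(\log w/\log\log w)$ depends only on $q$ and $w$. Index the bits of a $w$-bit string by the first $w$ points of $H^k$.

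Put $d=6kh$. Take a prime $p=O(d)$ with $p\ge\max(c_0,8)d$, and let $G'=\mathbb F_p^{3k}$, with points $y=(a,b,c)$. A hat denotes the polynomial extension, with individual degrees below $h$, of a function on a power of $H$. Unused positions are filled with zeros.

Set $\mathrm{Enc}(\sigma)(a,b,c)=\hat\sigma(a)$. To decode a table, take a nearest polynomial of degree at most $d$ and read its values at the points $(a,0,0)$, replacing non-Boolean values by 0.

For a satisfying assignment $A$, the honest proof contains $A_1(y)=\hat A(a)$, $A_2(y)=\hat A(b)$ and $A_3(y)=\hat A(c)$. These satisfy the following conditions on $H^{3k}$:

- $A_1(A_1-1)=0$ everywhere.
- $A_1=A_2=A_3$ at the points $(a,a,a)$.
- $u_i=A_2$ at $(a,b,0)$ whenever variable $b$ is bit $a$ of input $i$.
- For each $e\in\{0,1\}^3$, $\prod_l(A_l-e_l)=0$ at $(a,b,c)$ whenever "$A(a)=e_1$ or $A(b)=e_2$ or $A(c)=e_3$" is a clause.

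Each of these $O(1)$ conditions says that $\hat\chi\cdot\pi$ vanishes on $H^{3k}$. Here $\chi$ is a known indicator function, and $\pi$ is an expression of degree at most 3 in the $u_i$ and $A_l$. For the honest proof, $\hat\chi\pi$ has degree at most $d$. As in [BS], division by $\zeta(Y)=\prod_{e\in H}(Y-e)$ gives an identity
$$\hat\chi(y)\pi(y)=\sum_{l=1}^{3k}\zeta(y_l)Q_l(y),\qquad\deg Q_l\le d.\tag{4}$$

The table of the empty prefix lists the values of all the $A_l$ and all the $Q_l$. Let $F$ be the vector of these functions together with the $u_i$.

The first round picks $g\in G'$. Its table gives, at $y$, a vector of univariate polynomials of degree at most $d$, claimed to be $\lambda\mapsto F(y+\lambda g)$. The second round picks $\lambda\in\mathbb F_p$. At the random point $y$, the test checks:

- (i) the claimed value of $F(y+\lambda g)$;
- (ii) all identities (4);
- (iii) that $A_1$ and the $u_i$ are unchanged by the shift $(0,g_2,g_3)$, that $A_2$ is unchanged by $(g_1,0,g_3)$, and that $A_3$ is unchanged by $(g_1,g_2,0)$.

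The values $\hat\chi(y)$ and $\zeta(y_l)$ are hardwired into the circuit. Properties 1 and 2 and the parameter bounds follow.

Suppose the rejection probability is below $\eta$. By (i) and the low-degree test, every linear combination $\mu\cdot F$ is $2\eta$-close to a polynomial $P_\mu$ of degree at most $d$. The polynomials $P_{\mu+\mu'}$ and $P_\mu+P_{\mu'}$ agree on a fraction at least $1-6\eta>d/p$ of the points, so they are equal. Hence $P_\mu=\mu\cdot P$ for a vector $P$ of polynomials.

Where $F(y)\ne P(y)$, at least half of all $\mu$ detect the difference. So $F$ is $4\eta$-close to $P$.

With $P$ in place of $F$, each equation in (ii) and (iii) fails with probability at most $9\eta<1/2$. Each has degree at most $4d\le p/2$, so it holds identically by the Schwartz–Zippel lemma. Thus $P$ has the stated invariances and satisfies all the listed conditions. It therefore defines a satisfying assignment. The component of $P$ corresponding to $u_i$ is the unique nearest polynomial to $u_i$, so the inputs of this assignment are the strings $\mathrm{Dec}\,u_i$.

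*Proof of (b).* Using a universal circuit, express $C=1$ by $\mathrm{poly}(w)$ quadratic equations over $\mathbb F_2$ in a vector $z$ of $k=\mathrm{poly}(w)$ variables. The variables include the inputs and a description of $C$. The left sides are fixed linear forms in $(z,z\otimes z)$, and only the constant right sides depend on $C$.

Let $G'=\mathbb F_2^{k+k^2}$ and $\mathrm{Enc}(\sigma)(y)=\sum_{l\le w}\sigma_ly_l$. Write $\partial_gf(y)=f(y+g)-f(y)$. Let $\mathrm{Dec}\,u$ be a string $\sigma$ maximizing $\Pr_{y,g}[\partial_gu(y)=\mathrm{Enc}(\sigma)(g)]$.

The honest proof is $\pi(y)=\langle(z,z\otimes z),y\rangle$. With one round of randomness, check the following at $y$:

- (i) $\partial_g\partial_{g'}\pi=0$, for random $g,g'$;
- (ii) $\partial_{(a,0)}\pi\cdot\partial_{(b,0)}\pi=\partial_{(0,a\otimes b)}\pi$, for random $a,b\in\mathbb F_2^k$;
- (iii) $\partial_v\pi=e$, where $v$ and $e$ are the coefficient vector and right side of a random linear combination of the equations;
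- (iv) $\partial_gu_i=\partial_{g^{(i)}}\pi$ for each $i$, where $g^{(i)}$ places the first $w$ coordinates of $g$ at the coordinates of input $i$ and is zero elsewhere.

Properties 1 and 2 are immediate. Suppose the rejection probability is below $\eta$. By (i), for some $y_0$ the function $g\mapsto\partial_g\pi(y_0)$ passes the linearity test with probability above $1-\eta$. So $\pi$ is $\eta$-close to an affine function, say with linear part $(z,Z)$. For each fixed $g$, we then have $\partial_g\pi(y)=\langle(z,Z),g\rangle$ except with probability $2\eta$.

If $Z\ne z\otimes z$, check (ii) fails with probability at least $1/4-6\eta>\eta$. If an equation is violated, (iii) fails with probability at least $1/2-2\eta>\eta$. So $z$ solves the system.

By (iv), the $i$-th input of $z$ has agreement at least $1-3\eta>3/4$ in the definition of $\mathrm{Dec}\,u_i$. Distinct encodings agree on half of $G'$, so this input is the unique maximizer. ∎

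**Lemma 11.** *A 3-CNF can be converted in polynomial time into a shift system of constant width over a cyclic group, with the following properties. If the formula is satisfiable, some proof is always accepted. Otherwise every proof is rejected with probability at least an absolute constant $\theta>0$.*

*Proof.* We first describe how to compose a shift system with Lemma 10. The new group is $G\times G'$, and the rounds of $V_C$ are appended to the old rounds.

The honest table for an old prefix $\rho$ is $F_\rho(x,y)=\mathrm{Enc}(f_\rho(x))(y)$. The table for $(r,\rho')$ holds, at $(x,y)$, entry $y$ of table $\rho'$ in a proof for $V_{C_{r,x}}$. For the prefix $r$ itself, both entries are stored. The test runs $V_{C_{r,x}}$ on the inputs $F_{r|j_i}(x+h_i(r),\cdot)$. By property 1, its shifts do not depend on $(x,y)$, so this is a shift system.

Perfect completeness is preserved. For soundness, decode an arbitrary new proof by $f_\rho(x)=\mathrm{Dec}\,F_\rho(x,\cdot)$. By property 3, the new rejection probability is at least $\eta$ times that of the decoded proof.

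For a formula of size $n$, start with the trivial system of width $O(n)$ that reads a whole assignment. Compose twice with (a) and then once with (b). The widths become $\mathrm{polylog}\,n$, then $\mathrm{poly}(\log\log n)$, then $O(1)$. The final size is polynomial, and unsatisfiable formulas are rejected with probability at least $\eta^3$. The group is $G=\prod_{l=1}^k\mathbb Z_{p_l}$, with $k=O(\log n/\log\log n)$.

To make the group cyclic, consider the integer boxes
$$U=\prod_l[0,p_l),\qquad \Omega=\prod_l[0,2kp_l).$$
The number $L=|\Omega|=(2k)^k|G|$ is polynomial in $n$. Mixed-radix notation gives a homomorphism $\mathbb Z^k\to\mathbb Z_L$ that is bijective on $\Omega$. We use it to view tables on $\mathbb Z_L$ as tables on $\Omega$.

Add a last round that picks $u\in U$. At position $z\in\Omega$, put $y=z-u$, and accept if $y+U\not\subseteq\Omega$. Otherwise let $u_i\in U$ represent $u+h_i(r)\in G$. Query the points $z+(u_i-u)$, and apply the old circuit for $r$ and the image of $z$ in $G$. The shifts depend only on $(r,u)$.

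The periodic extension of a perfect proof is perfect. Conversely, condition on any $y$ with $y+U\subseteq\Omega$. Then $u$ is uniform, and the new test is exactly the old test on the tables restricted to $y+U$, which is a set of representatives for $G$. The event $y+U\subseteq\Omega$ has probability at least $(1-\frac1{2k})^k\ge\frac12$. So $\theta=\eta^3/2$ works. ∎

### 8.2 Proof of Theorem 2

Take the system of Lemma 11. Create one variable for each $(r,x)\in R\times\mathbb Z_L$, in lexicographic order. Its label has fields $a_0,\dots,a_t$, where $a_j$ claims to be $f_{r|j}(x)$, and fields $b_1,\dots,b_q$, which claim to be the query answers. Impose three types of constraints.

1. The unary constraint $C_{r,x}(b_1,\dots,b_q)=1$.
2. The equalities $b_i(r,x)=a_{j_i}(r,x+h_i(r))$.
3. For each $j<t$, writing $r=(\rho,\tau)$ with $\rho=r|j$, the equalities $a_j(\rho,\tau,x)=a_j(\rho,\psi(\tau),x)$. Here $\psi$ ranges over the maps of a monotone expander on $R_{j+1}\times\dots\times R_t$.

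Type 3 is the expander replacement of [PY], using monotone expanders.

For each $i$, the constraints of type 2 form two increasing partial maps, according to whether the addition wraps around. For each $j$ and $\psi$, those of type 3 form one increasing partial map.

A perfect proof satisfies all constraints. Conversely, suppose an assignment violates $v$ of them. Define $f_\rho(x)$ to be a most frequent value of $a_j(\rho,\tau,x)$ over $\tau$. Every other value occurs for at most half of the $\tau$. By expansion, at most $v/c_1$ fields $a_j$ disagree with this proof.

Each such field is referred to by at most $q$ constraints of type 2. So the proof fails at most $v+qv/c_1$ tests. For an unsatisfiable formula, $v=\Omega(|R|L)$.

Finally we pass from increasing maps to pages in the standard way (see [DW]). Append a copy $u'$ of every variable $u$, in reverse order. Join $u$ to $u'$ by a constraint requiring both equality and the unary constraint of $u$. Move each binary constraint from $(u,\varphi(u))$ to $(u,\varphi(u)')$.

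Each increasing partial map $\varphi$, including the identity, now gives a nested matching, which is a page. The number of pages and the alphabet are constant. Each violated equality between a variable and its copy affects $O(1)$ old constraints, so a linear gap remains. This proves Theorem 2, and with it Theorems 3 and 1. ∎
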